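\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Alphatheorem}{Theorem}
\renewcommand{\theAlphatheorem}{\Alph{Alphatheorem}}
\numberwithin{equation}{section}

\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\dS}{\mathrm{dS}^3}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ol}{\overline}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\CAT}{\mathrm{CAT}}

\title[Dual metrics of general convex boundaries]{Dual metrics of hyperbolic $3$-manifolds\\ with general convex boundary}
\author{Claude}
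\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a compact orientable $3$-manifold whose interior has a convex cocompact hyperbolic metric and whose boundary components have genus $>1$. We prove that a metric on $\partial M$ is the dual metric of a hyperbolic structure with convex boundary, disjoint from the convex core, if and only if it is locally $\CAT(1)$ and its closed geodesics contractible in $M$ are longer than $2\pi$. The hyperbolic structure is unique. No regularity is required of the metric or of the boundary.

This is the Alexandrov--Pogorelov theorem for the corresponding equivariant convex surfaces of de Sitter space. The smooth case is due to Schlenker, the polyhedral case to Prosanov, and the Fuchsian polyhedral case to Schlenker and Fillastre.
\end{abstract}

\maketitle

\section{Definitions and statements}

We first fix the vocabulary and list the known cases. The new theorems, labelled with letters, are in Subsection~\ref{sub:results}.

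\subsection{Convex boundaries and dual metrics.}

An oriented plane of the hyperbolic space $\Hy$ is a point of the de Sitter space $\dS$. The support planes of a closed convex set $C\subset\Hy$ form a convex surface $C^*\subset\dS$, and the path metric induced on $C^*$ is the \emph{dual metric} of $C$. If $\partial C$ is smooth and strictly convex, this is the third fundamental form. If $C$ is a polyhedron, it is a spherical metric with conical singularities, whose edge lengths are the exterior dihedral angles of $C$.

A compact orientable hyperbolic $3$-manifold with convex boundary is a quotient $N=C/\Gamma$, where $C\subset\Hy$ is closed and convex with non-empty interior, and $\Gamma\subset\mathrm{PSL}(2,\mathbb{C})$ is discrete and torsion-free. We call $N$ \emph{admissible} if $\partial N$ is disjoint from the convex core, or equivalently if $\partial N$ contains no complete geodesic of $N$. This is the condition for $C^*$ to contain no light-like segment. The surface $C^*/\Gamma$ is then canonically homeomorphic to $\partial N$ (Subsection~\ref{sub:manifolds}), so the dual metric is a metric on $\partial N$.

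Throughout, $M$ is a compact connected orientable $3$-manifold with non-empty boundary. Its interior admits a convex cocompact hyperbolic metric, and each component of $\partial M$ has genus $>1$. An \emph{admissible structure} on $M$ is a homeomorphism from $M$ to an admissible manifold. A \emph{metric} on $\partial M$ means a length metric on each component, inducing its topology. It is \emph{large} if it is locally $\CAT(1)$ and all its closed geodesics which are contractible in $M$ have length $>2\pi$.

Rivin and Hodgson \cite{RH} showed that the dual metrics of compact hyperbolic polyhedra are the large spherical cone-metrics on the sphere, and that the dual metric determines the polyhedron. The smooth analogue is in \cite{Sch96}. In higher genus the Fuchsian case came first, in \cite{LS} for smooth surfaces and in \cite{Schpoly,Fil} for polyhedra. Fillastre \cite[Question~2]{Fil} asked whether the dual metric can be prescribed, in a unique way, on the boundary of an arbitrary $M$. The answer is known for two classes of boundaries.

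\begin{theorem}[{Schlenker, \cite{Sch06}}]\label{thm:smooth}
Each smooth large metric of curvature $<1$ on $\partial M$ is the third fundamental form of a hyperbolic structure on $M$ with smooth strictly convex boundary. This structure is unique in its class.
\end{theorem}

\begin{theorem}[{Prosanov, \cite{ProDual}}]\label{thm:poly}
Each large spherical cone-metric on $\partial M$ is the dual metric of an admissible structure on $M$ with polyhedral boundary. This structure is unique in its class.
\end{theorem}

\subsection{General convex boundaries.}\label{sub:results}

For convex bodies of Euclidean space, the smooth and polyhedral theories are parts of a single one, where existence is due to Alexandrov and uniqueness to Pogorelov \cite{Pog}. We prove the corresponding statement for dual metrics.

\begin{Alphatheorem}\label{thm:A}
A metric on $\partial M$ is the dual metric of an admissible structure on $M$ if and only if it is large. Two admissible structures with the same dual metric are isometric, by a map isotopic to the identity relative to $\partial M$.
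\end{Alphatheorem}

The uniqueness is a consequence of a rigidity theorem for surfaces in de Sitter space.

\begin{Alphatheorem}\label{thm:B}
Let $C/\Gamma$ and $C'/\Gamma'$ be admissible manifolds with non-empty boundary and infinite fundamental group. Let $F:C^*\to C'^*$ be an isometry of the dual metrics, equivariant under an isomorphism $\Gamma\to\Gamma'$. Then $F$ is induced by an isometry of $\Hy$ sending $C$ to $C'$.
\end{Alphatheorem}

Comparing a given structure with the one provided by Theorem~\ref{thm:smooth} or~\ref{thm:poly}, we get a regularity statement.

\begin{Alphatheorem}
If the dual metric of an admissible structure on $M$ is smooth with curvature $<1$, the boundary is smooth and strictly convex. If it is a spherical cone-metric, the boundary is polyhedral.
\end{Alphatheorem}

\subsection{Outline of the proof --- organisation of the paper.}

The deformation method behind Theorems~\ref{thm:smooth} and~\ref{thm:poly} rests on infinitesimal rigidity, and uniqueness does not pass to limits. We compare two realisations directly instead.

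Section~\ref{sec:back} identifies each dual surface, completed by the limit set, with the sphere. In Section~\ref{sec:contr} we show that an inclusion of convex sets gives a contraction between their dual surfaces, and that some values of this contraction can be prescribed. A first application is that dual metrics are large.

Section~\ref{sec:rigid} proves Theorem~\ref{thm:B}. The isometry $F$ extends to a homeomorphism of the sphere, of Lefschetz number $2$. Near its fixed points we deform this homeomorphism, or its inverse, into a strict contraction. Each fixed point then has index $1$, so there are at most two. On the other hand, if $F$ changes the relative position of three distant support planes, then a suitable motion of $C'$ produces three fixed points.

In Section~\ref{sec:real} a large metric is realised as a limit of the smooth realisations given by Theorem~\ref{thm:smooth}. The compactness which this requires is proved in Section~\ref{sec:proper}.

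\subsection{Related results and borrowed ideas.}

For induced metrics without regularity, Slutskiy \cite{Slu} proved existence in quasi-Fuchsian manifolds and Prosanov \cite{ProFuchs} proved uniqueness in Fuchsian ones. Fillastre and Slutskiy \cite{FS} proved existence for non-positively curved surfaces in flat spacetimes. Dular and Schlenker showed that a convex core is determined by its bending lamination \cite{DS1}, and by its boundary metric \cite{DS2}. For anti-de Sitter spacetimes see \cite{ProAdS,PSS}. As far as we know, neither half of Theorem~\ref{thm:A} was known for a general large metric.

Counting fixed points after a three-point normalisation is an idea of the theory of circle domains, see He and Schramm \cite{HS}. Our contractions are a Lorentzian version of Moreau's sweeping process \cite{Mor}. They replace the Busemann--Feller lemma, of which an anti-de Sitter form appears in \cite{ProAdS}. That thin tubes force closed geodesics of length $2\pi$ was observed for polyhedra in \cite{RH}.

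\subsection{Cases not treated.}

Theorem~\ref{thm:B} does not cover compact convex bodies of $\Hy$, because the proof uses support planes far from each other. We also do not treat boundaries which meet the convex core, for which the dual metric degenerates.

\section{Backgrounds}\label{sec:back}

\subsection{Planes and discs.}\label{sub:discs}

We use the form $\la v,w\ra=-v_0w_0+\vec v\cdot\vec w$ on $\R^4$, and put $\dS=\{s:\la s,s\ra=1\}$ and $G=\mathrm{PSL}(2,\mathbb{C})$. The Klein model of $\Hy$ is the open unit ball $B$, and $B_R=\{|x|\le R\}$. For $x\in\ol B$ we write $\hat x=(1,x)$. A point of $\Hy$ is also identified with the unit vector proportional to $\hat x$.

A point $s\in\dS$, which we call a \emph{plane}, defines a half-space and, on the other side of it, a closed disc:
\[
H(s)=\{x\in\Hy:\la x,s\ra\le0\},\qquad D(s)=\{z\in\Sp:\la\hat z,s\ra\ge0\}.
\]
If $D(s)$ has centre $u\in\Sp$ and radius $\alpha\in(0,\pi)$, then $s=(\cos\alpha,u)/\sin\alpha$. In these coordinates the de Sitter metric is $(du^2-d\alpha^2)/\sin^2\alpha$. Let $\theta$ be the spherical distance. If $p$ has centre $v$ and radius $\beta$, then
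\begin{equation}\label{eq:chord}
1-\la s,p\ra=\frac{\cos(\alpha-\beta)-\cos\theta(u,v)}{\sin\alpha\,\sin\beta}.
\end{equation}
We write $s\preceq p$ if $D(s)\subset D(p)$, that is, if $\theta(u,v)\le\beta-\alpha$. Two planes are \emph{nested} if $s\preceq p$ or $p\preceq s$.

Suppose that a path $p(t)$ in $\dS$ satisfies $-\dot p=b\,q$, with $b(t)>0$ and $q(t)\in\Hy$. We call $q(t)$ its \emph{velocity point}. This point lies on the plane $p(t)$. Moreover $\la\hat z,p(t)\ra$ is strictly increasing for each $z\in\ol B$, so the disc $D(p(t))$ grows.

Here is the basic example. Let $q(t)$ be a geodesic starting on the plane $s$ and entering the interior of $H(s)$, and let $p(t)$ be the \emph{translate} of $s$ along it. Since $p$ is parallel along $q$, we have $\dot p=\la p,\dot q\ra q$, where $\la p,\dot q\ra$ is a negative constant. So the velocity point is $q(t)$.

\subsection{Dual surfaces.}

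Let $C\subset\Hy$ be closed, convex and non-empty. Let $\ol C$ be its closure in $\ol B$, and $\Lambda(C)=\ol C\cap\Sp$. Put
\[
\alpha_C(u)=\min_{x\in\ol C}\arccos(x\cdot u)\in[0,\pi).
\]
Thus $\cos\alpha_C$ is the Euclidean support function of $\ol C$, and $\alpha_C$ vanishes exactly on $\Lambda(C)$. For $u\notin\Lambda(C)$, the plane of centre $u$ and radius $\alpha_C(u)$ is a \emph{support plane}, and the points realising the minimum are its \emph{contact points}. The support planes form the dual surface $C^*$. We regard the points of $\Lambda(C)$ as discs of radius $0$, and we identify $C^*\cup\Lambda(C)$ with $\Sp$ by taking centres.

The function $u\mapsto\arccos(x\cdot u)$ is $|x|$-Lipschitz. So if $x$ realises the minimum for $u$, then
\begin{equation}\label{eq:lip}
\alpha_C(v)\le\arccos(x\cdot v)\le\alpha_C(u)+|x|\,\theta(u,v).
\end{equation}
In particular, if $C\subset B_R$ with $R<1$, then $\alpha_C$ is $R$-Lipschitz, and by \eqref{eq:chord}
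\begin{equation}\label{eq:equiv}
c_R^{-1}\,\theta(u,v)^2\le1-\la s,p\ra\le c_R\,\theta(u,v)^2\qquad(s,p\in C^*),
\end{equation}
where $c_R$ depends only on $R$.

We say that $C$ is \emph{admissible} if it has non-empty interior and none of its support planes has a contact point on $\Sp$.

\begin{lemma}\label{lem:adm}
Let $C$ be admissible and $m>0$.
\begin{itemize}
\item[1)] For $u\ne v$ we have $|\alpha_C(u)-\alpha_C(v)|<\theta(u,v)$.
\item[2)] If $\ol C_n\to\ol C$ in the Hausdorff topology, there is $R<1$ such that, for large $n$, the support planes of $C_n$ of radius $\ge m$ have all their contact points in $B_R$.
\item[3)] For $R$ close to $1$, the sets $C$ and $C\cap B_R$ have the same support planes of radius $\ge m$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\alpha_C(v)=\alpha_C(u)+\theta(u,v)$, then \eqref{eq:lip} shows that $x$ lies on $\Sp$ and is a contact point for $v$. This proves 1). If 2) failed, a limit of contact points would be an ideal contact point of $C$. For 3), apply 2) to the constant sequence and to $C\cap B_{R_n}$ with $R_n\to1$, and recall that supporting a convex set is a local property.
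\end{proof}

So $C^*$ is locally the graph of a function with Lipschitz constant $<1$. Its Lipschitz curves are space-like, and their length is the limit of the sums of the \emph{chords} $(2-2\la s,p\ra)^{1/2}$ over fine subdivisions. The dual metric $d_C$ is the resulting path metric on each component of $C^*$. It is locally bi-Lipschitz to $\theta$. The same definitions apply to any non-empty compact convex set.

\subsection{Admissible manifolds.}\label{sub:manifolds}

Suppose that $\Lambda(C)$ has at least two points, and let $C_0\subset C$ be its convex hull. If $C$ is admissible then $C_0$ lies in the interior of $C$, since a face of $C$ meeting $C_0$ has ideal points. Conversely, let $C/\Gamma$ be a compact manifold whose boundary misses the convex core. Then $\Lambda(C)$ is the limit set, and $C$ contains a uniform neighbourhood of $C_0$. A plane passing through a point of $\Lambda(C)$ comes arbitrarily close to $C_0$, so it does not support $C$. Hence $C/\Gamma$ is admissible if and only if $C$ is.

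Let $C$ be admissible. For $z\in\Sp\setminus\Lambda(C)$, let $r_z$ be the ray which leaves $C_0$ orthogonally and ends at $z$. It meets $\partial C$ exactly once. Among the planes orthogonal to $r_z$ with $z$ in their disc, exactly one supports $C$. Conversely, each support plane has a unique common perpendicular with $C_0$. This gives homeomorphisms
\[
\partial C\;\simeq\;\Sp\setminus\Lambda(C)\;\simeq\;C^*
\]
which commute with isometries. We use them to view the dual metric as a metric on $\partial C$.

\section{Contractions between dual surfaces}\label{sec:contr}

\subsection{Sweeping.}

\begin{proposition}\label{prop:sweep}
Let $(K_t)_{0\le t\le1}$ be a continuous non-increasing family of non-empty compact convex subsets of $\Hy$. There is a continuous map $T:K_0^*\to K_1^*$ with the following properties.
\begin{itemize}
\item[1)] $s\preceq T(s)$ for all $s$.
\item[2)] $\la T(s),T(s')\ra\ge\la s,s'\ra$ for all $s,s'$. In particular $T$ does not increase lengths.
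\item[3)] Let $p(t)$ be a piecewise $C^1$ path from a point of $K_0^*$ to a point of $K_1^*$. Suppose that $K_t\subset H(p(t))$, and that $-\dot p(t)=b(t)\hat q(t)$ with $b(t)\ge0$ and $q(t)\in K_t$. Then $T(p(0))=p(1)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $K_0\subset B_R$. We mollify the Euclidean support functions in $t$ and average them over small rotations. This gives a smooth function $h(t,u)$ with $\partial_th\le0$. It is the support function of convex sets $K_t^\epsilon\subset B_R$ within Euclidean distance $\epsilon$ of $K_t$. The contact point in the direction $u$ is $x=hu+\nabla h$, and $|x|^2=h^2+|\nabla h|^2$.

Consider on $\Sp$ the flow of
\[
\dot u=\lambda\nabla h,\qquad\lambda=\frac{\partial_th}{1-|x|^2}\le0.
\]
Along a trajectory, $\sigma=(h,u)$ satisfies
\[
\dot\sigma=\big(\partial_th+\lambda|\nabla h|^2,\ \lambda\nabla h\big)=\lambda\big(1-h^2,\ \nabla h\big)=\lambda(\hat x-h\sigma).
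\]
The support plane $s=\sigma/\sqrt{1-h^2}$ is orthogonal to both $\dot s$ and $\hat x$. Therefore
\[
\dot s=-a\hat x,\qquad a=-\lambda/\sqrt{1-h^2}\ge0.
\]
The time coordinate of this equation bounds $\int_0^1a\,dt$ in terms of $R$.

The discs $D(s(t))$ grow. For two trajectories,
\[
\frac{d}{dt}\la s,s'\ra=-a\la\hat x,s'\ra-a'\la\hat x',s\ra\ge0,
\]
because $x,x'\in K_t^\epsilon\subset H(s)\cap H(s')$. So the time-one maps satisfy 1) and 2). By \eqref{eq:equiv} they are uniformly Lipschitz. We let $T$ be a limit of these maps as $\epsilon\to0$.

For 3), take the trajectory $s(t)$ which starts with the same centre as $p(0)$. The point $x$ is $\epsilon$-close to $K_t$, and $q$ is $\epsilon$-close to $K_t^\epsilon$. Hence
\[
\frac{d}{dt}\la s,p\ra=-a\la\hat x,p\ra-b\la\hat q,s\ra\ge-c\,\epsilon\,(a+b),
\]
with $c$ independent of $\epsilon$. In the limit $\la T(p(0)),p(1)\ra\ge1$. Both planes belong to $K_1^*$, so they are equal by \eqref{eq:equiv}.
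\end{proof}

Any two compact convex sets $K\supset L$ are joined by the family $(1-t)K+tL$ of the Klein model. So there is always such a map $K^*\to L^*$. By 3) it fixes $K^*\cap L^*$.

The next lemma provides strict contractions.

\begin{lemma}\label{lem:equi}
Let $L$ be the $\delta$-neighbourhood of a compact convex set $L_0$. The support planes of $L$ are the planes $p=\cosh\delta\;s+\sinh\delta\;x$, where $s\in L_0^*$ and $x$ is a contact point of $s$. The map $\pr:L^*\to L_0^*$, $p\mapsto s$, is well defined, satisfies $p\preceq\pr(p)$, and multiplies chords by at most $1/\cosh\delta$.
\end{lemma}

\begin{proof}
A support plane $p$ of $L$ is at distance $\delta$ from $L_0$. The point $x$ is the foot of their common perpendicular, and $s$ is the translate of $p$ along it. For two such planes we have $\la s_1,x_2\ra\le0$, $\la x_1,s_2\ra\le0$ and $\la x_1,x_2\ra\le-1$. Hence
\[
1-\la p_1,p_2\ra\ge\cosh^2\delta\,\big(1-\la s_1,s_2\ra\big).\qedhere
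\]
\end{proof}

\subsection{Comparison and convergence of dual metrics.}

\begin{lemma}\label{lem:chord}
Let $C$ be admissible and $s,p\in C^*$ with $\la s,p\ra>-1$. Then $s$ and $p$ lie in the same component of $C^*$, and $d_C(s,p)\le\arccos\la s,p\ra$.
\end{lemma}

\begin{proof}
We may assume $s\ne p$. The two planes meet along a line. For $R$ close to $1$, the geodesic arc of $\dS$ from $s$ to $p$ lies in $K^*$, where $K=H(s)\cap H(p)\cap B_R$. Apply the contraction $K^*\to(C\cap B_R)^*$. The image of the arc joins $s$ to $p$ and is not longer. Its radii have a lower bound independent of $R$, so it lies in $C^*$ by Lemma~\ref{lem:adm}.
\end{proof}

\begin{lemma}\label{lem:conv}
If compact convex sets $K_n$ converge to a compact convex set $K$ with non-empty interior, then $d_{K_n}\to d_K$ uniformly on $\Sp\times\Sp$.
\end{lemma}

\begin{proof}
Put the origin inside $K$. For small $\eta>0$ and large $n$ we have $(1+\eta)K\supset K_n\supset(1-\eta)K$. This gives contractions
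\[
((1+\eta)K)^*\longrightarrow K_n^*\longrightarrow((1-\eta)K)^*.
\]
The three radius functions are $O(\eta)$-close, and have a common Lipschitz constant $<1$. By 1) of Proposition~\ref{prop:sweep}, the contractions move centres by $O(\eta)$.

In terms of the support function $h$, the dual metric is $\big((1-h^2)du^2-dh^2\big)/(1-h^2)^2$. So the dual metrics of $(1\pm\eta)K$ are $(1+O(\eta))$-bi-Lipschitz to $d_K$. As all these metrics are bounded by a fixed multiple of $\theta$, we get $|d_{K_n}-d_K|=O(\eta)$.
\end{proof}

\subsection{Dual metrics are large.}

For polyhedra the following is proved in \cite{RH,CD}.

\begin{proposition}\label{prop:large}
The dual metric of an admissible convex set $C$ is locally $\CAT(1)$, and its closed geodesics have length $>2\pi$.
\end{proposition}

\begin{proof}
Consider a closed curve $c:\R/\ell\mathbb{Z}\to C^*$ satisfying
\begin{equation}\label{eq:geod}
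c''+c=x\,\nu,\qquad\la c,x\ra=0\quad\nu\text{-almost everywhere},
\end{equation}
where $\nu$ is a non-negative measure and $x(t)\in\Hy$. We first show that $\ell>2\pi$. Suppose the contrary, and define a periodic function $k\ge0$ on $[0,\ell]$ by
\[
k(t)=\frac{\cos(t-\ell/2)}{2\sin(\ell/2)}\quad\text{if }\ell<2\pi,\qquad k(t)=\frac{(\pi-t)\sin t}{2\pi}\quad\text{if }\ell=2\pi.
\]
In the first case $k''+k=\delta_0$, so $c=k*(x\nu)$. In the second case $k''+k=\delta_0-\frac1\pi\cos t$, and the measure $x\nu$ is orthogonal to $\cos$ and $\sin$. So $c=k*(x\nu)$ up to a combination of these two functions. In both cases
\[
0=\int\la c,x\ra\,d\nu=\iint k(t-t')\,\la x(t),x(t')\ra\,d\nu(t)\,d\nu(t'),
\]
while $\la x(t),x(t')\ra\le-1$.

If $\ell<2\pi$ then $k>0$, so $\nu=0$ and $c=0$, which is absurd. If $\ell=2\pi$, the support of $\nu$ lies in a pair $\{t_0,t_0+\pi\}$, and so $c(t_0+\pi)=-c(t_0)$. Then $C$ is contained in a plane, which is excluded.

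Now let $C$ be compact, smooth and strictly convex. The dual metric has curvature $<1$. Its geodesics satisfy \eqref{eq:geod}, where $x$ is the contact point and the density of $\nu$ is given by the second fundamental form. So there is no closed geodesic of length $\le2\pi$, and $C^*$ is $\CAT(1)$ \cite[II.4.16]{BH}.

A general compact $C$ is a limit of such bodies, so $C^*$ is $\CAT(1)$ by Lemma~\ref{lem:conv}. Its geodesics of length $<\pi$ are unique, hence are uniform limits of geodesics $c_n$ of the approximations. The measures $c_n''+c_n$ take values in the cone over a fixed compact convex subset of $\Hy$. They converge as distributions, hence as measures, and \eqref{eq:geod} passes to the limit.

Finally, being locally $\CAT(1)$ and equation \eqref{eq:geod} are local properties. By 3) of Lemma~\ref{lem:adm} they hold for every admissible $C$.
\end{proof}

A closed geodesic of the boundary of $C/\Gamma$ which is contractible in $C/\Gamma$ lifts to a closed geodesic of $C^*$. So the condition in Theorem~\ref{thm:A} is necessary.

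\section{Rigidity}\label{sec:rigid}

\subsection{Isometric pairs.}

An \emph{isometric pair} $(C,C',F)$ consists of two admissible convex sets and an orientation-preserving homeomorphism
\[
F:\Sp=C^*\cup\Lambda(C)\longrightarrow C'^*\cup\Lambda(C')=\Sp
\]
which restricts to an isometry from $C^*$ to $C'^*$. Since $G$ is connected, $(C,gC',gF)$ is also an isometric pair for each $g\in G$.

A \emph{coincidence} is a plane or ideal point $s\in C^*\cup\Lambda(C)$ such that $Fs$ is the same plane or ideal point. A fixed point of $F$ on $\Sp$ is a weaker notion, as it only requires the two discs to have the same centre.

\begin{lemma}\label{lem:generic}
In the situation of Theorem~\ref{thm:B}, after replacing $C'$ by its mirror image if necessary, $F$ extends to an isometric pair. For almost every $g\in G$, the pair $(C,gC',gF)$ has no coincidence.
\end{lemma}

\begin{proof}
Write $\gamma\mapsto\gamma'$ for the isomorphism, and fix $o\in C$ and $o'\in C'$. The map $\gamma o\mapsto\gamma'o'$ is a quasi-isometry from $C$ to $C'$. It induces a homeomorphism $\Lambda(C)\to\Lambda(C')$, by which we extend $F$.

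Any sequence in $C^*$ can be written $\gamma_nt_n$, with $t_n$ in a compact set. It tends to $\xi\in\Lambda(C)$ if and only if $\gamma_no$ does, because its contact points stay at bounded distance from $\gamma_no$. The same holds for $C'$. So the extension is a homeomorphism of $\Sp$, and a reflection makes it orientation-preserving.

The map $F$ is locally Lipschitz on $C^*$, and the stabiliser of a plane has dimension $3$. So the elements $g$ with a coincidence in $C^*$ form a countable union of Lipschitz images of subsets of $\R^5$. This set has measure zero in $G$.

Put $r_\gamma=e^{-\dist(o,\gamma o)}$ and $r_\gamma'=e^{-\dist(o',\gamma'o')}$. The domains of discontinuity are non-empty, so $\sum r_\gamma^2$ and $\sum r_\gamma'^2$ converge. By cocompactness, the ray from $o$ to any $\xi\in\Lambda(C)$ passes within a fixed distance of $\gamma o$ for infinitely many $\gamma$. By the Morse lemma, the ray from $o'$ to $F\xi$ passes within a fixed distance of $\gamma'o'$ for the same $\gamma$.

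Hence there are discs $O_\gamma,O'_\gamma\subset\Sp$, of radii $O(r_\gamma)$ and $O(r'_\gamma)$, such that each pair $(\xi,F\xi)$ lies in infinitely many of the sets $O_\gamma\times O'_\gamma$. Inside a compact subset of $G$, the elements $g$ for which $gO'_\gamma$ meets $O_\gamma$ form a set of measure $O(r_\gamma^2+r_\gamma'^2)$. The Borel--Cantelli lemma concludes.
\end{proof}

\begin{definition}\label{def:forward}
Let $(C,C',F)$ be an isometric pair. A plane $s\in C^*$ is \emph{forward} if there are a point $x\in C$, a compact convex set $Q$ in the interior of $\conv(C\cup C')$, and a $C^1$ path from $s$ to $Fs$ such that
\begin{itemize}
\item the velocity points of the path belong to $\conv(\{x\}\cup Q)$;
\item the last velocity point is in the interior of this set.
\end{itemize}
The plane $s$ is \emph{backward} if $Fs$ is forward for $(C',C,F^{-1})$.
\end{definition}

Such a path can be perturbed near its end so as to reach any plane close to $Fs$. It follows that a forward or backward plane remains so for $(C,gC',gF)$, for all $g$ close to the identity.

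The examples we need are the following. Suppose that $Fs$ is a non-trivial translate of $s$ along a segment going from a contact point $x$ of $s$ to an interior point of $C$ or of $C'$. Then $s$ is forward, with $Q$ a small ball around that interior point.

We call $s_1,s_2,s_3\in C^*$ a \emph{separated triple} if the discs $D(s_i)$ are pairwise disjoint and the discs $D(Fs_i)$ are pairwise disjoint.

\subsection{Counting fixed points.}

\begin{proposition}\label{prop:count}
An isometric pair without coincidence has no separated triple all of whose planes are forward or backward.
\end{proposition}

\begin{proof}
Write $\alpha=\alpha_C$ and $\alpha'=\alpha_{C'}$, and suppose that $s_1,s_2,s_3$ is such a triple. We denote by $\ind$ the fixed point index.

\emph{Step 1: localisation.} Let
\[
E=\{u\in\Sp:\ \theta(u,Fu)\le\alpha'(Fu)-\alpha(u)\}
\]
be the compact set of those $s$ with $D(s)\subset D(Fs)$. A point of $E\cap\Lambda(C)$ would be a coincidence, so $\alpha>0$ on $E$. Also $\alpha<\alpha'$ on $E$. This follows from 1) of Lemma~\ref{lem:adm} when $Fu\ne u$, and from the absence of coincidence when $Fu=u$.

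Choose an open set $U\supset E$ with $\ol U\subset\{0<\alpha<\alpha'\}$. In the same way, the pair $(C',C,F^{-1})$ gives sets $E'\subset U'$ with $\ol{U'}\subset\{0<\alpha'<\alpha\}$. The sets $U$ and $U'$ are disjoint, and every fixed point of $F$ lies in $E\cup E'$. By the Lefschetz formula,
\begin{equation}\label{eq:lef}
2=\ind(F,U)+\ind(F,U')=\ind(F^{-1},U)+\ind(F,U').
\end{equation}
The second equality holds because $F$ preserves the orientation of a manifold of even dimension.

We will show that $\ind(F^{-1},U)$ is at least the number of forward planes among the $s_i$. By symmetry, $\ind(F,U')$ is at least the number of backward ones. This contradicts \eqref{eq:lef}.

\emph{Step 2: a contraction.} Let $I$ be the set of indices of the forward planes, and $m=\min_{\ol U}\alpha>0$. Choose $R$ so close to $1$ that 3) of Lemma~\ref{lem:adm} applies to $C$ and $C'$ with this $m$. We also require that, for $i\in I$, the convex hull of $(C\cup C')\cap B_R$ contains the set $\conv(\{x\}\cup Q)$ of Definition~\ref{def:forward}.

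Let $L$ be the $\delta$-neighbourhood of $L_0=C'\cap B_R$, and
\[
K=\conv\big((C\cap B_R)\cup L\big).
\]
Since $\alpha<\alpha'$ on $\ol U$, the planes of $\ol U\subset C^*$ are support planes of $K$ when $\delta$ is small.

For $i\in I$ we have $s_i\preceq Fs_i$, so $s_i\in E$ and $Fs_i\in L_0^*$. Choose $p_i\in L^*$ with $\pr(p_i)=Fs_i$. For small $\delta$ the plane $p_i$ is close to $Fs_i$. So there is a $C^1$ path $p_i(t)$, $0\le t\le1$, from $s_i$ to $p_i$, whose velocity points $q_i(t)$ lie in $K$. Put
\[
K_t=K\cap\bigcap_{i\in I}H(p_i(t)),\qquad0\le t\le1.
\]
This family is non-increasing and starts from $K$. It contains $L$, which has interior points, so it is continuous.

The point $q_i(t)$ lies on the plane $p_i(t)$, hence in the closed half-space bounded by $D(p_i)$. The discs $D(p_j)\subset D(Fs_j)$ are pairwise disjoint. So for $j\neq i$ this half-space is contained in $H(p_j)\subset H(p_j(t))$. Thus $q_i(t)\in K_t$.

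We continue the family by linear interpolation from $K_1$ to $L$, and the paths by the constants $p_i$. Proposition~\ref{prop:sweep} gives a map $T:K^*\to L^*$ with $T(s_i)=p_i$ for $i\in I$. Let $T_+$ be the restriction of $\pr\circ T$ to $\ol U$. Then $s\preceq T_+(s)$. So $T_+(s)$ has radius at least $m$, and belongs to $C'^*$. Moreover $T_+$ multiplies lengths by at most $1/\cosh\delta$, and $T_+(s_i)=Fs_i$ for $i\in I$.

\emph{Step 3: the index.} Let $\phi=F^{-1}\circ T_+:\ol U\to C^*$. For $u\in\ol U$, put $v=T_+(u)$. We have $\theta(u,v)\le\alpha'(v)-\alpha(u)<\pi$. As $\alpha'$ is $1$-Lipschitz, every point $w$ of the spherical segment from $u$ to $v$ satisfies
\begin{equation}\label{eq:segment}
\theta(u,w)\le\alpha'(w)-\alpha(u).
\end{equation}
Sliding $w$ along this segment gives a homotopy $u\mapsto F^{-1}(w)$ from $F^{-1}$ to $\phi$. By \eqref{eq:segment}, all the fixed points of this homotopy lie in $E$. Hence $\ind(F^{-1},U)=\ind(\phi,U)$.

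Since $F$ is an isometry, $\phi$ is locally $(1/\cosh\delta)$-Lipschitz for $d_C$. So its fixed points are isolated. Near a fixed point $s$ the metric is $\CAT(1)$, and we can deform $\phi$ to the constant map $s$ along the geodesics issuing from $s$. This creates no other fixed point, so $s$ has index $1$. The planes $s_i$, $i\in I$, are fixed by $\phi$. Therefore $\ind(\phi,U)\ge|I|$.
\end{proof}

\subsection{Three planes.}

\begin{lemma}\label{lem:degree}
Let $s_1,s_2,s_3$ be a separated triple of an isometric pair. There is $g\in G$ such that, for the pair $(C,gC',gF)$, each $s_i$ is forward, backward, or a coincidence.
\end{lemma}

\begin{proof}
Put $s_i'=Fs_i$. Fix contact points $x_i\in C$ of $s_i$ and $x_i'\in C'$ of $s_i'$, and interior points $o\in C$ and $o'\in C'$. For $g\in G$ write $\alpha=\alpha_C$ and $\alpha'=\alpha_{gC'}$. Let $u_i$ be the centre of $s_i$, and $v_i=v_i(g)$ the centre of $gs_i'$.

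If $\alpha(u_i)<\alpha'(u_i)$, we say that $s_i$ \emph{moves}. In that case we translate $s_i$ along the segment from $x_i$ to $go'$ until it supports $gC'$, and we let $a_i(g)$ be the centre of the resulting plane. Otherwise we put $a_i(g)=u_i$. During the translation $p(t)$, the maximum of $\la\hat x,p(t)\ra$ over $x\in g\ol{C'}$ is strictly increasing and ends positive. So the stopping time is unique, and $a_i:G\to\Sp$ is continuous.

Symmetrically, $gs_i'$ \emph{moves} if $\alpha'(v_i)<\alpha(v_i)$. We then translate it along the segment from $gx_i'$ to $o$ until it supports $C$, and we let $b_i(g)$ be its centre. Otherwise $b_i(g)=v_i$.

Let $a_i^\tau$ and $b_i^\tau$, $0\le\tau\le1$, run along the spherical segments from $u_i$ to $a_i$ and from $v_i$ to $b_i$. Suppose that $a_i^\tau(g)=b_i^\tau(g)=w$. If $s_i$ moves, then as in \eqref{eq:segment}
\[
\alpha'(w)\ge\alpha(u_i)+\theta(u_i,w).
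\]
With 1) of Lemma~\ref{lem:adm}, this gives $\alpha(w)<\alpha'(w)$. If $gs_i'$ moves we get the opposite inequality. So at most one of the two planes moves, and there are three cases.
\begin{itemize}
\item If $s_i$ moves, then $w=v_i$ and $s_i\preceq gs_i'$. If moreover $\tau=1$, then $gs_i'$ is the translate of $s_i$, so $s_i$ is forward.
\item If $gs_i'$ moves, then $gs_i'\preceq s_i$, and for $\tau=1$ the plane $s_i$ is backward.
\item If neither moves, then $u_i=v_i=w$ and $\alpha(w)=\alpha'(w)$. So $s_i$ is a coincidence.
\end{itemize}
It therefore suffices to solve the system $a_i(g)=b_i(g)$, $i=1,2,3$.

The solutions of the systems $a_i^\tau(g)=b_i^\tau(g)$ stay in a compact subset of $G$. Indeed, let $g_n\to\infty$. After extraction there are $z_\pm\in\Sp$ such that $g_n\to z_+$ uniformly on compact subsets of $\Sp\setminus\{z_-\}$. As the triple is separated, some index satisfies $z_+\notin D(s_i)$ and $z_-\notin D(s_i')$. For large $n$ the discs $D(s_i)$ and $g_nD(s_i')$ are then disjoint, whereas for a solution they are nested.

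At $\tau=0$ the system says that $gD(s_i')$ has centre $u_i$ for each $i$. We deform it further by shrinking each $D(s_i')$ to its centre $z_i$. The solutions still stay in a compact set: two of the three discs avoid $z_-$, so the centres of their images under $g_n$ both tend to $z_+$, while the $u_i$ are distinct.

The final system $gz_i=u_i$ has exactly one solution, and this solution is transverse. Hence the map $(a_i,b_i)_i:G\to(\Sp\times\Sp)^3$ has odd intersection number with the product of the three diagonals. So it meets this product.
\end{proof}

\begin{proposition}\label{prop:three}
Let $(C,C',F)$ be an isometric pair such that $(C,gC',gF)$ has no coincidence for a dense set of $g\in G$. For each separated triple there is $g\in G$ with $gFs_i=s_i$ for $i=1,2,3$.
\end{proposition}

\begin{proof}
Replace $C'$ by its image under the element given by Lemma~\ref{lem:degree}, and keep the notation of that proof. Suppose that some $s_i$ is not a coincidence. We claim that an arbitrarily small motion of $C'$ makes all three planes forward or backward. Those which are already so remain so.

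If $s_3$ is the only coincidence of the triple, we apply to $C'$ a small translation along the segment from $x_3$ to $o$. Then $s_3$ becomes forward.

Suppose that $s_2$ and $s_3$ are coincidences. Let $s_2(t)$ be the translate of $s_2$ along $[x_2,o]$, and $s_3'(t')$ the translate of $s_3'$ along $[x_3',o']$. The functions
\[
t\mapsto\la s_2(t),s_3\ra\qquad\text{and}\qquad t'\mapsto\la s_2',s_3'(t')\ra
\]
agree at $0$. They are strictly increasing, because the velocity points are interior to $C$ and to $C'$ respectively. So they take the same value for some arbitrarily small $t,t'>0$.

The inner product is the only invariant of a pair of disjoint discs under $G$. Hence there is $g$ close to the identity with $gs_2'=s_2(t)$ and $gs_3'(t')=s_3$. For $(C,gC',gF)$, the plane $s_2$ is forward and $s_3$ is backward. This proves the claim.

A further small motion removes all coincidences of the pair, and keeps the three planes forward or backward. This contradicts Proposition~\ref{prop:count}.
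\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}.}

By Lemma~\ref{lem:generic}, Proposition~\ref{prop:three} applies. The limit set is nowhere dense and the support function of $\ol C$ is not linear, so $C^*$ spans $\R^4$. Let $Z\subset C^*$ be a compact subset which spans $\R^4$.

Choose a basis of $\R^4$ in $C^*$, and apply to it a high power of a non-trivial $\gamma\in\Gamma$. We get a basis $t_1,\dots,t_4\in C^*$ as close as we like to the attracting fixed point of $\gamma$. Take also $r\in C^*$ close to the repelling fixed point. The discs of the planes of $Z$ stay away from $\Lambda(C)$, and those of $F(Z)$ stay away from $\Lambda(C')$. So we can arrange that $(s,t_j,r)$ is separated for all $s\in Z$ and all $j$. Proposition~\ref{prop:three} then gives
\begin{equation}\label{eq:gram}
\la Fs,Ft_j\ra=\la s,t_j\ra\qquad(s\in Z,\ 1\le j\le4).
\end{equation}

As $Z$ spans $\R^4$, the $Ft_j$ form a basis. So \eqref{eq:gram} shows that $F$ agrees on $Z$ with a linear map $A$. This map does not change when $Z$ is enlarged, so $F=A$ on $C^*$. By \eqref{eq:gram} again, $A$ preserves the Lorentzian form.

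For $x$ interior to $C$, the time-like vector $Ax$ has negative product with every element of $C'^*$. If it were past-directed, the point $-Ax$ of $\Hy$ would lie beyond every support plane of $C'$. This is impossible, since some of these planes have disjoint discs. So $A$ is an isometry of $\Hy$. A closed convex set is the intersection of its supporting half-spaces, hence $A(C)=C'$. \qed

\medskip

In the situation of Theorem~\ref{thm:A}, two structures with the same dual metric give an equivariant isometry $F$. The map $A$ is equivariant as well, so it descends to an isometry between the two manifolds. Seen on $M$, it is the identity on the boundary, because the identifications of Subsection~\ref{sub:manifolds} are natural. The geodesic homotopy between the lifts shows that it is homotopic to the identity relative to $\partial M$. By Waldhausen's theorem \cite[Theorem~7.1]{Wal}, it is isotopic to the identity relative to $\partial M$. This proves the uniqueness in Theorem~\ref{thm:A}.

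\section{Realisation of metrics}\label{sec:real}

Fix a large metric $d$ on $\partial M$. Let $\Gamma=\pi_1M$, and let $\Sigma$ be the boundary of the universal cover of $M$. Metrics on $\partial M$ are lifted to $\Sigma$ with the same name.

\subsection{Smooth approximations.}

\begin{lemma}\label{lem:approx}
The metric $d$ is a uniform limit of smooth large metrics $d_n$ of curvature $<1$. Their injectivity radii are bounded from below and their areas are bounded from above.
\end{lemma}

\begin{proof}
A locally $\CAT(1)$ closed surface is a uniform limit of smooth Riemannian surfaces of curvature $\le1$ \cite{CHRT}. After multiplication by $1+1/n$, the curvature is $<1$. The smooth structure may depend on $n$. This is harmless, since any two are related by a homeomorphism isotopic to the identity.

We use the following fact, proved as in \cite{PI}: a smooth disc $\Delta$ of curvature $\le1$ with geodesic boundary contains a point at distance at least $\pi/2$ from $\partial\Delta$. Suppose not. Then each normal geodesic from $\partial\Delta$ reaches its cut point before any focal point, and so meets there a second minimising segment. Two such segments cut off an arc of $\partial\Delta$. Minimising segments do not cross. So, starting again from the midpoint of the arc, we get a subarc of the same kind and of at most half the length. These arcs shrink to a point. There the normal exponential map fails to be locally injective at a distance $<\pi/2$, which is a contradiction.

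If the injectivity radii tended to $0$, Klingenberg's lemma would give simple closed geodesics of $d_n$ of length tending to $0$. By uniform convergence they would bound discs of diameter tending to $0$, against the fact above. So the injectivity radii are at least some $r_0>0$.

Closed geodesics of $d_n$ are therefore minimising on arcs of length $r_0$. If some of them had length $\le2\pi$ and were contractible in $M$ for infinitely many $n$, they would subconverge to a closed geodesic of $d$ with the same two properties. Hence $d_n$ is large for large $n$.

Finally, fix a fine triangulation of $\partial M$ and replace each triangle by the $d_n$-geodesic triangle with the same vertices. This defines a map close to the identity, hence surjective. Each of these small triangles has area at most $2\pi$, by comparison with the sphere. So the areas are bounded.
\end{proof}

By Theorem~\ref{thm:smooth}, $d_n$ is realised by a manifold $C_n/\rho_n(\Gamma)$ with smooth strictly convex boundary. The sets $C_n$ are admissible. Let $x_n:\Sigma\to\partial C_n$ be the developing map of the boundary, and $s_n:\Sigma\to C_n^*$ its Gauss map. The map $s_n$ is an equivariant isometry for $d_n$.

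\begin{proposition}\label{prop:proper}
After applying isometries and extracting a subsequence:
\begin{itemize}
\item[1)] $\rho_n$ converges to a discrete and faithful representation $\rho$;
\item[2)] $\ol C_n$ converges to the closure of a $\rho$-invariant admissible convex set $C$;
\item[3)] $s_n$ converges to an equivariant map $s:(\Sigma,d)\to C^*$, which is injective and locally isometric.
\end{itemize}
\end{proposition}

The proof is given in Section~\ref{sec:proper}.

\subsection{Final steps.}

Let $N=C/\rho(\Gamma)$. It is a connected $3$-manifold with boundary, not yet known to be compact. Compose $s$ with the homeomorphism $C^*\simeq\partial C$. By invariance of domain, the result descends to an embedding $j$ of $\partial M$ onto a union of components of $\partial N$. The universal covers of $M$ and $N$ are contractible, so by equivariance $j$ extends to a homotopy equivalence $M\to N$.

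The boundary $\partial M$ is null-homologous in $M$, so $j(\partial M)$ is null-homologous in $N$. With coefficients in $\mathbb{Z}/2$, the kernel of $H_2(\partial N)\to H_2(N)$ is the image of $H_3(N,\partial N)$. It is zero if $N$ is not compact, and it is generated by the whole boundary otherwise. Hence $N$ is compact and $j(\partial M)=\partial N$. In particular $N$ is an admissible manifold, and $s$ is an isometry onto $C^*$.

We now have a homotopy equivalence between Haken manifolds which restricts to a homeomorphism of the boundaries. It is homotopic, relative to the boundary, to a homeomorphism \cite[Theorem~13.6]{Hem}. This homeomorphism is an admissible structure on $M$ with dual metric $d$. This ends the proof of Theorem~\ref{thm:A}, given Proposition~\ref{prop:proper}.

\section{Properness}\label{sec:proper}

We keep the notation of Section~\ref{sec:real}, and $n$ is always large. Balls of a fixed small radius in $\Sigma$ project isometrically to $\partial M$, for $d$ and for all the $d_n$. Cutting paths into short pieces, we see that a $d_n$-ball of given radius in $\Sigma$ lies in a $d$-ball whose radius does not depend on $n$, and conversely.

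\subsection{Limits of the convex sets.}

The \emph{shadow} of a convex set on one of its support planes is its orthogonal projection to that plane.

\begin{lemma}\label{lem:shadow}
The shadows of the sets $C_n$ have uniformly bounded area.
\end{lemma}

\begin{proof}
By the Gauss equation and the Gauss--Bonnet formula, the boundary of $C_n/\rho_n(\Gamma)$ has area $\operatorname{area}(d_n)-2\pi\chi(\partial M)$. This is bounded.

Let $s=s_n(a)$, and let $y$ be an interior point of the shadow on $s$. The line orthogonal to $s$ at $y$ crosses the interior of $C_n$. Let $z\in D(s)$ be its endpoint, and $x_n(b)$ the point where it leaves $C_n$ in the direction of $z$. Then $z$ is interior to both $D(s)$ and $D(s_n(b))$. These two discs do not cover the sphere, since $C_n$ has interior points. By \eqref{eq:chord}, $\la s,s_n(b)\ra>-1$. So $d_n(a,b)<\pi$ by Lemma~\ref{lem:chord}.

The interior of the shadow is thus covered by the projection of the image under $x_n$ of a $d_n$-ball of radius $\pi$. Such a ball covers $\partial M$ with bounded multiplicity, and the projection does not increase areas.
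\end{proof}

Let $\mathcal{K}$ be the set of non-empty closed convex sets $K\subset\Hy$ such that $\ol K$ is a Hausdorff limit of $g_n\ol C_n$ along a subsequence, with $g_n\in G$. This set is invariant under $G$, and is closed under Hausdorff limits which meet $\Hy$. Each $K\in\mathcal{K}$ has an ideal point, since each $C_n$ has one. Each support plane of $K$ is a limit of support planes of the $g_nC_n$. So all shadows of $K$ have finite area.

\begin{lemma}\label{lem:limits}
Every $K\in\mathcal{K}$ is admissible.
\end{lemma}

\begin{proof}
Otherwise some support plane of $K$ has an ideal contact point $\xi$. (If $K$ has empty interior, take a plane containing $K$.) We first deduce that $\mathcal{K}$ contains a line.

Let $\ell$ be a line containing a ray of $K$ which ends at $\xi$. Translate $K$ along $\ell$, away from $\xi$. In the limit we get $K_1\in\mathcal{K}$ containing $\ell$, with a support plane $p_1$ containing $\ell$.

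The shadow of $K_1$ on $p_1$ is convex, contains $\ell$ and has finite area. So its translates along $\ell$ converge to $\ell$. A limit $K_2\in\mathcal{K}$ of translates of $K_1$ therefore lies in the plane $p_2$ through $\ell$ orthogonal to $p_1$. The same argument applied to $K_2$ and $p_2$ shows that $\ell\in\mathcal{K}$.

So we may assume that $\ol C_n\to\ol\ell$, with $\ell$ passing through the origin. The planes containing $\ell$ form a closed geodesic $p_t$, $t\in\R/2\pi\mathbb{Z}$, of $\dS$. Let $p_t^n\in C_n^*$ have the same centre as $p_t$, so that $p_t^n\to p_t$. For $|t-t'|<\pi$, Lemma~\ref{lem:chord} gives
\[
d_{C_n}(p_t^n,p_{t'}^n)\le|t-t'|+o(1).
\]

For the reverse inequality, choose $y_n\in C_n$ tending to the origin. Take $R$ such that a shortest path from $p^n_t$ to $p^n_{t'}$ lies in $(C_n\cap B_R)^*$, and apply the contraction $T:(C_n\cap B_R)^*\to\{y_n\}^*$. Its target is the round sphere of planes through $y_n$. As $p_t^n\preceq T(p_t^n)$, we have $T(p_t^n)\to p_t$. Hence
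\[
d_{C_n}(p_t^n,p_{t'}^n)\ge|t-t'|-o(1).
\]

Now pull the curves $t\mapsto p^n_t$ back to $\Sigma$, and translate them by $\Gamma$ into a compact set. They subconverge to a closed geodesic of $(\Sigma,d)$ of length $2\pi$. This is impossible because $d$ is large.
\end{proof}

\begin{lemma}\label{lem:spacelike}
There are constants $r,c>0$ such that $d_n(a,b)\le r$ implies $\dist(x_n(a),x_n(b))\le c$.
\end{lemma}

\begin{proof}
Suppose that $d_n(a_n,b_n)\to0$ while $\dist(x_n(a_n),x_n(b_n))\to\infty$. Normalise so that $x_n(a_n)$ is the origin, and extract a limit $K\in\mathcal{K}$ of the $C_n$. It is admissible by Lemma~\ref{lem:limits}. The plane $s_n(a_n)$ has radius $\pi/2$.

By 2) of Lemma~\ref{lem:adm}, the support planes of $C_n$ of radius $\ge\pi/4$ have their contact points in a fixed ball $B_R$. On this part of $C_n^*$, the dual length is bounded from below by a fixed multiple of the spherical length. So a short path issuing from $s_n(a_n)$ stays in this part. Hence $x_n(b_n)\in B_R$, a contradiction.
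\end{proof}

\subsection{Convergence of the representations.}

For each component of $\partial M$, choose a component $\Sigma_i$ of $\Sigma$ above it and a point $a_i\in\Sigma_i$. Let $\Gamma_i$ be the stabiliser of $\Sigma_i$. By Lemma~\ref{lem:spacelike},
\begin{equation}\label{eq:disp}
\sup_n\ \dist\big(x_n(a_i),\rho_n(\gamma)x_n(a_i)\big)<\infty\qquad\text{for each }\gamma\in\Gamma_i.
\end{equation}
The group $\Gamma_i$ is not cyclic. Indeed, the homology of a boundary component of genus $k>1$ has an image of rank at least $k$ in $H_1(M)$.

\begin{lemma}\label{lem:reps}
The sequence $\rho_n$ is bounded up to conjugation.
\end{lemma}

\begin{proof}
Otherwise a rescaled subsequence converges to an action of $\Gamma$ on a real tree, with no global fixed point and with cyclic or trivial arc stabilisers \cite{Bes,Pau}. By \eqref{eq:disp}, each element of $\Gamma_i$ fixes a point of the tree. As $\Gamma_i$ is finitely generated, it has a fixed point.

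The group $\Gamma$ is torsion-free, hyperbolic and not cyclic. The relative form of the Rips theorem \cite[Theorem~9.6]{BF} then gives a non-trivial splitting of $\Gamma$ over a cyclic or trivial subgroup, in which each $\Gamma_i$ is conjugate into a vertex group.

Choose an equivariant map from the universal cover of $M$ to the Bass--Serre tree, sending each component of $\Sigma$ to a vertex. The preimage of the midpoints of the edges gives a closed two-sided surface in $M$, which can be made incompressible. Its components have cyclic or trivial fundamental group, so they are spheres. As $M$ is irreducible they can be removed. The splitting is therefore trivial, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:proper}.}

By Lemma~\ref{lem:reps} we may assume that $\rho_n\to\rho$. A limit of discrete faithful representations of a non-elementary group is discrete and faithful \cite[Chapter~8]{Kap}. This proves 1).

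The points $x_n(a_i)$ stay in a compact subset of $\Hy$. Otherwise, by \eqref{eq:disp}, the group $\rho(\Gamma_i)$ would fix an ideal point. It would then be abelian, hence cyclic since $\Gamma$ is hyperbolic and torsion-free. So a subsequence of $\ol C_n$ converges to the closure of some $C\in\mathcal{K}$. This set is $\rho$-invariant, and it is admissible by Lemma~\ref{lem:limits}. This proves 2).

By Lemma~\ref{lem:spacelike} and equivariance, the maps $x_n$ are locally uniformly bounded on $\Sigma$. Both $s_n$ and its derivatives along $d_n$-unit vectors are unit vectors orthogonal to $x_n$. So the maps $s_n$ are locally bounded and equicontinuous. A subsequence converges to an equivariant map $s:\Sigma\to C^*$.

By Lemma~\ref{lem:adm}, near a given point of $C^*$ the surfaces $C_n^*$ and $C^*$ agree with $(C_n\cap B_R)^*$ and $(C\cap B_R)^*$ for a fixed $R$. By Lemma~\ref{lem:conv} their dual metrics converge there. As $d_n\to d$, the map $s$ is locally isometric. Finally, if $s(a)=s(b)$ then $\la s_n(a),s_n(b)\ra\to1$. Lemma~\ref{lem:chord} gives $d_n(a,b)\to0$, so $a=b$. This proves 3). \qed

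\end{document}
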